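\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textit{(\roman*)},nosep,leftmargin=*}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Un}{\mathcal{U}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\I}{\mathbb{I}}
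\newcommand{\R}{\mathbb{R}}
\newcommand{\Tst}{T_{\mathrm{st}}}
\newcommand{\Top}{T_{\mathrm{op}}}

\title{Exact Quantum Control at the Boundary:\\ every unitary operator in uniform time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a quantum particle on a compact Riemannian manifold, controlled only through a real Robin coefficient on a connected part of the boundary. We prove that the weak limits of its unitary propagators are exactly the contraction-valued solutions of the Schr\"odinger equation with no boundary condition on that part. This turns reachability into a convex problem and gives a formula for the minimal control time. Under a geometric control condition we then prove exact controllability on the whole unitary group. For instance, let $\Omega\subset\R^d$, $d\geq2$, be a bounded smooth domain with connected boundary, and let $T\geq|\Omega|^{2/d}$. Then every unitary operator on $L^2(\Omega)$ is the propagator at time $T$ of a real Robin coefficient which is smooth for $t<T$. On an interval, one real function of time suffices.
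\end{abstract}

\section{Introduction}

The aim of this article is to determine which evolutions of a quantum system can be produced by changing only its boundary conditions, and how long this takes.

Infinite-dimensional quantum systems are usually controlled by external fields. Approximate controllability in large time holds under spectral conditions, both for states and for propagators \cite{CMSS,BCCS}, and for several models it holds for states in small time \cite{DN,BP1,BP2}. Exact controllability in the Hilbert space is impossible for bounded control operators, by the theorem of J.M.~Ball, J.E.~Marsden and M.~Slemrod \cite{BMS}. The positive results that we know of concern finitely many states in Sobolev spaces. In dimension one they go back to K.~Beauchard \cite{Be,BL} and now include global theorems \cite{MN,Ne,BDR}; in higher dimension they are local \cite{Pu,BL2}.

In Quantum Control at the Boundary the control is instead the self-adjoint extension of a fixed symmetric operator. A.~Balmaseda's dissertation \cite{Ba} showed that the scheme is viable, by proving approximate controllability in a weak sense for a one-parameter family of boundary conditions on Quantum Circuits. With D.~Lonigro and J.M.~P\'erez-Pardo he obtained approximate controllability for graph-like manifolds, moving walls and point interactions \cite{BLP1,BLP2,BLP3}; see also \cite{Ma} for a local result with a point interaction. The global results rest on \cite{CMSS,BCCS}, and their control time depends on the states and on the accuracy. The dissertation closes by asking for stronger notions of controllability, for wider families of boundary conditions and for optimal control.

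We address these questions for the simplest local self-adjoint boundary conditions:
\begin{equation}\label{eq:system}
 i\partial_t\Psi=H\Psi\ \text{ in }\Omega,\qquad
 \partial_\nu\Psi=u(t,x)\Psi\ \text{ on }\Gamma,\qquad
 \Psi=0\ \text{ on }\partial\Omega\smallsetminus\Gamma .
\end{equation}
Here $H\geq0$ is the Laplace--Beltrami operator of a compact manifold $\Omega$, the set $\Gamma\subset\partial\Omega$ is open and connected, and the control $u$ is real. Our results are the following.
\begin{enumerate}
\item \emph{Relaxation} (Theorem~\ref{thm:relax}, Corollary~\ref{cor:relax}). The weak limits of the propagators of \eqref{eq:system} are all the solutions $W(t)$ with $W(0)=\I$ and $\|W(t)\|\leq1$ of the \emph{linear} problem obtained by deleting the condition on $\Gamma$.
\item \emph{Approximate controllability and minimal time} (Theorems~\ref{thm:approx} and~\ref{thm:time}). For every $\Gamma$, and with no spectral hypothesis, the propagators are strongly dense in the unitary group. The minimal time $\Tst\in(0,\infty]$ needed to connect all states is given by a variational formula.
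\item \emph{Exact controllability} (Theorem~\ref{thm:exact}). Under a geometric control condition there is a finite time $\Top$ such that, for $T>\Top$, \emph{every unitary operator on $L^2(\Omega)$ is exactly the propagator of \eqref{eq:system} at time $T$}. For $T>\Tst$ any two unit vectors of $L^2(\Omega)$ are connected exactly. Both thresholds are sharp.
\end{enumerate}
For a Euclidean domain with connected boundary $\Gamma=\partial\Omega$ one has $\Top<|\Omega|^{2/d}$. For an interval of length $L$ controlled at one end, where $u$ is a single real function of time, $\Top<\frac43L^2$ (Corollary~\ref{cor:euclid}). The controls in \textit{(iii)} are smooth for $t<T$. A singular instant cannot be avoided, since smooth controls preserve the form domain. To our knowledge, exact controllability on the full unitary group had not been obtained for a Schr\"odinger equation with boundary or bilinear controls.

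The proof of \textit{(i)} uses the boundary as a memory. A large attractive Robin coefficient binds states to $\Gamma$, and these obey a Schr\"odinger equation on $\Gamma$; in the static case this was shown by K.~Pankrashkin and N.~Popoff \cite{PP}. A resonant modulation, in the spirit of the rotating wave approximation \cite{Ch}, couples them to the bulk. The probability missing from a contractive solution can then be stored on $\Gamma$ and returned later. To rearrange what is stored we use the fast phases of A.~Duca and V.~Nersesyan \cite{DN} and the fast flows and dilations of K.~Beauchard and E.~Pozzoli \cite{BP1,BP2}. Contractive solutions play a role similar to that of subsolutions in convex integration \cite{DS}. For \textit{(iii)} we show that the operators approximately reachable in any short time fill an open set for the strong topology, and we iterate. The linear ingredients of this step, namely extension of the domain, Gramians and resolvent estimates, come from linear control theory \cite{Le,BZ,Mi}.

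The article is organised as follows. Section~\ref{sec:systems} introduces the control system and its relaxed dynamics. Section~\ref{sec:surface} studies the surface states, and Section~\ref{sec:relax} proves the relaxation theorem. The controllability results are obtained in Section~\ref{sec:control}. Section~\ref{sec:concl} lists some open problems.

\section{Boundary control systems and relaxed dynamics}\label{sec:systems}

This section fixes the notation and proves three lemmas used throughout the article.

\subsection{Robin control systems}

Let $\Omega$ be a compact, connected, smooth Riemannian manifold of dimension $d\geq1$ with smooth boundary, and let $\Gamma\subset\partial\Omega$ be non-empty, open and connected. If $d=1$, then $\Omega$ is an interval and $\Gamma$ is one of its ends. We write $\Hi=L^2(\Omega)$, $\gamma$ for the trace, $\partial_\nu$ for the outward normal derivative, and
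\[
 P=i\partial_t-H .
\]
Inner products are anti-linear in the first argument and $\dagger$ denotes the adjoint. The unitary group $\Un$ of $\Hi$ carries the strong operator topology, for which it is a metrisable topological group. An \emph{$N$-frame} is a row of $N$ vectors, regarded as a linear map defined on $\mathbb C^N$. We write $\|\cdot\|$ for its operator norm and $\|\cdot\|_2$ for its Hilbert--Schmidt norm.

For real $v\in C_c^\infty(\Gamma)$, the form
\[
 h_v(\Psi,\Phi)=\langle\dd\Psi,\dd\Phi\rangle-\int_\Gamma v\,\overline{\gamma\Psi}\,\gamma\Phi,
 \qquad
 \Hi^+=\{\Phi\in H^1(\Omega):\gamma\Phi=0\text{ a.e.\ on }\partial\Omega\smallsetminus\Gamma\},
\]
is closed and semibounded on $\Hi^+$. Let $H_v$ be the self-adjoint operator representing it. By Green's formula every $H_v$ extends the densely defined symmetric operator $S$ given by $H$ on
\[
 \dom S=\{\Phi\in H^2(\Omega)\cap H^1_0(\Omega):\partial_\nu\Phi=0\text{ on }\Gamma\}.
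\]

A \emph{regular control} on $[s,t]$ is a real function $u\in C_c^\infty((s,t)\times\Gamma)$. The forms $h_{u(t)}$ then have constant domain and a common lower bound, and they are smooth in $t$. By J.~Kisy\'nski's theorem \cite[Thm.~8.1]{Ki} there is a unique unitary propagator $U_u$ which maps $\dom H_{u(s)}$ onto $\dom H_{u(t)}$ and solves the strong Schr\"odinger equation on these domains.

\begin{definition}
An \emph{admissible control} on $[0,T]$ is a concatenation $u$ of regular controls on intervals $[t_j,t_{j+1}]$, with $t_0=0$ and $t_j\uparrow T$, such that $U_u(t,0)$ converges in $\Un$ as $t\to T$. The limit is denoted by $U_u(T,0)$.
\end{definition}

An admissible control is smooth on $[0,T)\times\Gamma$, and $U_u(t,s)=U_u(t,0)U_u(s,0)^{-1}$ is a jointly strongly continuous unitary propagator on the closed interval $[0,T]$.

\subsection{Relaxed solutions}

\begin{definition}
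A \emph{relaxed solution} on a compact interval is a weakly continuous curve $w$ in $\Hi$ such that, for all $s,t$,
\begin{equation}\label{eq:relaxed}
 \langle\Phi,w(t)\rangle-\langle\Phi,w(s)\rangle=-i\int_s^t\langle S\Phi,w(\sigma)\rangle\,\dd\sigma,\qquad\Phi\in\dom S .
\end{equation}
A curve $W$ of frames or of bounded operators is a relaxed solution if $W(\cdot)\xi$ is one for every vector $\xi$. It is \emph{contractive} if $\|W(t)\|\leq1$ for all $t$. A \emph{relaxed propagator} is a contractive relaxed solution $W:[0,T]\to\mathcal B(\Hi)$ with $W(0)=\I$.
\end{definition}

The curves $U_u(s+\cdot,s)$ are relaxed propagators, and so is $e^{-itA}$ for every self-adjoint extension $A$ of $S$. Relaxed solutions are bounded. They can be added, concatenated, translated in time and multiplied on the right by constant operators. They can also be reversed: $\overline{W(T-t)}$ is a relaxed solution whenever $W$ is, where $\overline W\xi=\overline{W\bar\xi}$.

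\begin{lemma}\label{lem:speed}
If $W_j$ are relaxed propagators and $t_j\to0$, then $W_j(t_j)\to\I$ strongly.
\end{lemma}
\begin{proof}
By \eqref{eq:relaxed}, $|\langle\Phi,W_j(t_j)\Psi-\Psi\rangle|\leq t_j\|S\Phi\|\|\Psi\|$ for $\Phi$ in a dense set. Contractions which converge weakly to $\I$ converge strongly.
\end{proof}

Given an open set $\Gamma'\subset\Gamma$ of full measure, let $\mathcal E(\Gamma')$ be the space of functions in $C^\infty(\Omega)$ whose trace has compact support in $\Gamma'$.

\begin{lemma}\label{lem:smooth}
Let $W$ be a relaxed solution on $[0,T]$ with values in $N$-frames. There are polynomials $w_j(t)$ with coefficients in $\mathcal E(\Gamma')^N$ such that
\[
 \sup_t\|Pw_j(t)\|\to0,\qquad \limsup_j\sup_t\|w_j(t)\|\leq\sup_t\|W(t)\|,
\]
and $w_j(t)\to W(t)$ weakly for every $t$. The convergence is in norm at every point where $W$ is norm continuous.
\end{lemma}
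\begin{proof}
We first check that $\mathcal E=\mathcal E(\Gamma')$ is a core for $S^\dagger$. Green's formula gives $S\subset(H|_{\mathcal E})^\dagger$. Conversely, let $\Phi\in\dom(H|_{\mathcal E})^\dagger$. Since $\mathcal E$ contains the Dirichlet eigenfunctions, $\Phi\in H^2\cap H^1_0$. Green's formula then gives $\partial_\nu\Phi=0$ on $\Gamma'$, so $\Phi\in\dom S$.

Extend $W$ to $\R$ using the group $e^{-itH_0}$, and mollify in time. By \eqref{eq:relaxed} the result is a smooth curve in $(\dom S^\dagger)^N$ which solves $iw'=S^\dagger w$. It has the required bound, and the required convergence as the mollifier shrinks. Finally, approximate it in $C^1([0,T];(\dom S^\dagger)^N)$ by polynomials with coefficients in the core.
\end{proof}

\subsection{Stability}

The next estimate is uniform in the Robin coefficient, which is allowed to be infinitely repulsive.

\begin{lemma}\label{lem:stab}
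Let $B$ be a relatively compact open subset of $\Gamma$ and let $\Psi\in C^1([s,t];H^2(\Omega)^N)$. Suppose that for each $\sigma\in[s,t]$ there is a real function $u_\sigma\in C^\infty(B)$, tending to $-\infty$ at $\partial B$, such that
\[
 \partial_\nu\Psi(\sigma)=u_\sigma\,\gamma\Psi(\sigma)\ \text{ on }B,\qquad\gamma\Psi(\sigma)=0\ \text{ on }\partial\Omega\smallsetminus B .
\]
Then, with the infimum taken over regular controls on $[s,t]$,
\[
 \inf_v\|U_v(t,s)\Psi(s)-\Psi(t)\|_2\leq\int_s^t\|P\Psi\|_2\,\dd\sigma .
\]
\end{lemma}
\begin{proof}
Fix $\sigma$ and extend $u_\sigma$ by $-\infty$ to $\Gamma$. It is then the pointwise limit of a decreasing sequence $v_j\in C_c^\infty(\Gamma)$. By the monotone convergence theorem for forms \cite[Thm.~S.14]{RS}, $H_{v_j}$ converges in the strong resolvent sense to the operator $A_\sigma$ representing the form $\sup_jh_{v_j}$. The domain of this form consists of the $\Phi\in\Hi^+$ with $\gamma\Phi=0$ outside $B$ and $\int_B|u_\sigma||\gamma\Phi|^2<\infty$. Since $|u_\sigma||\gamma\Psi|^2=|\gamma\Psi||\partial_\nu\Psi|$ is integrable, Green's formula shows that $\Psi(\sigma)\in(\dom A_\sigma)^N$ and $A_\sigma\Psi(\sigma)=H\Psi(\sigma)$. In the same way, $S\subset A_\sigma$. Now
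\[
 e^{-ihA_\sigma}\Psi(\sigma)-\Psi(\sigma)+ihH\Psi(\sigma)=-i\int_0^h(e^{-ih'A_\sigma}-\I)H\Psi(\sigma)\,\dd h' .
\]
The right-hand side is $o(h)$ uniformly in $\sigma$, by Lemma~\ref{lem:speed} and the compactness of $\{H\Psi(\sigma)\}_\sigma$. Hence
\[
 \|e^{-ihA_\sigma}\Psi(\sigma)-\Psi(\sigma+h)\|_2\leq h\|P\Psi(\sigma)\|_2+o(h).
\]
Summing over a fine partition gives the estimate, up to an arbitrarily small error, for a product of operators $e^{-ihA_\sigma}$. Each factor is a strong limit of operators $e^{-ihH_{v_j}}$. By Lemma~\ref{lem:speed}, each of these is a strong limit of propagators of regular controls, obtained by switching $v_j$ on and off quickly.
\end{proof}

\section{Surface states}\label{sec:surface}

In this section $d\geq2$ and $n=d-1$. We show that Robin controls simulate a system on $\widehat\Hi=\Hi\oplus L^2(\Gamma)$ whose second component can be controlled at will. We shall use the following chart.

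\begin{lemma}\label{lem:chart}
There are an open set $D\subset\Gamma$ of full measure, a diffeomorphism $x:D\to\R^n$ and a real function $\phi\in C^\infty(D)$ such that $\nabla\phi=x\cdot\partial_x$ and the metric at $x=0$ is the Euclidean one.
\end{lemma}
\begin{proof}
Give $\Gamma$ an auxiliary complete metric and remove the cut locus of a point $o$. What remains is an open set $D$ of full measure. It is diffeomorphic to a star-shaped open subset of $\R^n$, and hence to $\R^n$. Returning to the original metric, choose a diffeomorphism $y:D\to\R^n$ such that $y(o)=0$ and $\dd y(o)$ is an isometry.

The functions $|y|^2/2$ and $\operatorname{dist}(o,\cdot)^2/2$ differ by $O(|y|^3)$. Gluing them at a small scale gives a proper function $\phi_0\geq0$, equal to the second one near $o$, whose only critical point is $o$. Put $\phi=\varsigma\circ\phi_0$, where $\varsigma$ is the identity near $0$ and $\varsigma'>0$ is so small at infinity that $\nabla\phi\cdot\nabla\phi_0$ is bounded. The flow $f_s$ of $\nabla\phi$ is then complete, and all its orbits tend to $o$ as $s\to-\infty$. In normal coordinates $x$ near $o$ it is $x\mapsto e^sx$. Extend these coordinates to $D$ by $x=e^s\,x\circ f_{-s}$ with $s$ large.
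\end{proof}

\subsection{The bulk--surface system}

Near $\partial\Omega$ we use the distance $r$ to the boundary as a coordinate. The volume is $\rho\,\dd r\,\dd\mu_{\partial\Omega}$, with $\rho=1$ at $r=0$. Fix a cut-off $0\leq\chi(r)\leq1$, supported in this collar and equal to $1$ near $r=0$. For a function $v$ on $[0,\infty)\times\partial\Omega$ put $\mathcal Lv=\chi\rho^{-1/2}v$. A direct computation gives
\begin{equation}\label{eq:collar}
\begin{aligned}
 P\mathcal Lv&=\mathcal L(i\partial_t+\partial_r^2-L_r)v+\rho^{-1/2}(2\chi'\partial_rv+\chi''v),\\
 \partial_\nu\mathcal Lv&=(-\partial_rv+mv)|_{r=0}.
\end{aligned}
\end{equation}
Here $m=\frac12\partial_r\rho|_{r=0}$ and $L_r$ is a second order differential operator on $\partial\Omega$, smooth in $r$. Moreover $L_0=H_\partial+q$, where $H_\partial\geq0$ is the Laplace--Beltrami operator of $\partial\Omega$ and $q$ is real and smooth.

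For $k\in\mathbb N$ define $J_k(t):\widehat\Hi\to\Hi$ by
\[
 J_k(t)(w,b)=w+\mathcal L\big(\sqrt{2k}\,e^{ik^2t-kr}\,b\big).
\]
As $k\to\infty$ one has $J_k(t)(w,b)\to w$ weakly and $\|J_k(t)\xi\|\to\|\xi\|$, uniformly in $t$ and on compact subsets of $\widehat\Hi$. For $N$-frames $\xi,\eta$ in $\widehat\Hi$ and $s<t$ we define the \emph{cost}
\[
 c_{s,t}(\xi,\eta)=\limsup_{k\to\infty}\ \inf_u\|U_u(t,s)J_k(s)\xi-J_k(t)\eta\|_2 ,
\]
where $u$ runs over the regular controls on $[s,t]$. By unitarity, the cost is $1$-Lipschitz in each frame and
\begin{equation}\label{eq:triangle}
 c_{s,t}(\xi,\xi'')\leq c_{s,\sigma}(\xi,\xi')+c_{\sigma,t}(\xi',\xi''),\qquad s<\sigma<t .
\end{equation}

Given real functions $\alpha\in C_c^\infty(D)$ and $Q\in C^\infty(D)$, consider the operator
\[
 \mathcal A_{\alpha,Q}(w,b)=\big(Hw,\ (H_\partial+Q)b+\alpha\,\partial_\nu w\big)
\]
on the dense domain $\mathcal D_\alpha=\{(w,b)\in C^\infty(\Omega)\times C_c^\infty(D):\gamma w=\alpha b\}$. A curve $(w,b)$ in $\mathcal D_\alpha^N$ is called smooth if $w$ and $b$ are jointly smooth and $b(t)$ is supported in a fixed compact subset of $D$.

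\begin{proposition}\label{prop:layer}
Every smooth curve $\xi:[s,t]\to\mathcal D_\alpha^N$ satisfies
\[
 c_{s,t}(\xi(s),\xi(t))\leq\int_s^t\|i\xi'-\mathcal A_{\alpha,Q}\,\xi\|_2\,\dd\sigma .
\]
\end{proposition}

Before proving it we construct the periodic modulation. Put $\Lambda e^{il\theta}=\sqrt l\,e^{il\theta}$ for $l\geq0$.

\begin{lemma}\label{lem:cell}
There are trigonometric polynomials $F_j$ containing only frequencies $l\geq2$, and real trigonometric polynomials $V_j$, such that
\[
 F^\varepsilon=\varepsilon+e^{i\theta}+\sum_{j=1}^4\varepsilon^jF_j
 \qquad\text{and}\qquad
 V^\varepsilon=1-2\varepsilon\cos\theta+\sum_{j=2}^4\varepsilon^jV_j
\]
satisfy $\Lambda F^\varepsilon-V^\varepsilon F^\varepsilon=O(\varepsilon^5)$ as polynomials in $\varepsilon\in\R$.
\end{lemma}
\begin{proof}
The terms of order $0$ and $1$ vanish if $F_1=-e^{2i\theta}/(\sqrt2-1)$. Suppose that the truncations $F,V$ of order $j-1$ give $\Lambda F-VF=\varepsilon^jE+O(\varepsilon^{j+1})$. The mean of $\overline F(\Lambda F-VF)$ is real, so the mean of $e^{-i\theta}E$ is real. The equation of order $j$ is
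\[
 V_j=e^{-i\theta}E+e^{-i\theta}(\Lambda-1)F_j .
\]
Its last term is an arbitrary trigonometric polynomial with positive frequencies. It can therefore be chosen so that $V_j$ is real.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:layer}]
Write $\xi=(w,b)$. We shall construct frames $\Psi_k$ to which Lemma~\ref{lem:stab} applies and such that, uniformly in time,
\begin{equation}\label{eq:goal}
 \Psi_k=J_k\xi+o(1),\qquad P\Psi_k=J_k(i\xi'-\mathcal A_{\alpha,Q}\,\xi)+o(1)\qquad\text{in }\Hi^N .
\end{equation}
The proposition then follows by letting $k\to\infty$.

\emph{The coefficient.} Let $\mathcal K\subset D$ be a compact set containing the supports of $\alpha$ and $b$, and let $B\supset\mathcal K$ be an open coordinate ball. Take $\zeta\in C^\infty(\partial\Omega)$ positive on $B$, zero elsewhere and equal to $1$ on $\mathcal K$. The sphere $\partial B$ has codimension two in $\Omega$, so logarithmic cut-offs around it tend to zero in $H^1(\Omega)$. Their traces are real smooth functions $\eta_k$, equal to $1$ near $\partial B$ and to $0$ on $\mathcal K$, which tend to zero in $H^{1/2}(\partial\Omega)$. By the trace theorem there are functions $z_k$ with
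\[
 \gamma z_k=\zeta/k,\qquad\partial_\nu z_k=-2\eta_k,\qquad z_k\to0\ \text{ in }H^2(\Omega).
\]
Put $\theta=k^2t$, $\varepsilon=\alpha/\sqrt{2k}$ and $\beta=(q-m\alpha^2-Q)/2$. On $B$ define
\[
 u_k=k\,\frac{1-2\eta_k}{\zeta}+k\big(V^\varepsilon(\theta)-1\big)+m+\frac\beta k .
\]
This function is real and tends to $-\infty$ at $\partial B$. On $\mathcal K$ it equals $kV^\varepsilon+m+\beta/k$.

\emph{The boundary condition.} Write $\Res(\Psi)=\partial_\nu\Psi-u_k\gamma\Psi$ on $B$. We denote by $O_*(k^{-1})$ a trigonometric polynomial in $\theta$ of bounded degree whose coefficients are $O(k^{-1})$ in $C^2([s,t]\times\partial\Omega)$. Let $g=\partial_\nu w-m\gamma w$, and let $\tilde g$ be a smooth extension of $g$ to $\Omega$ with $\partial_\nu\tilde g=0$. Expand $F^\varepsilon=\varepsilon+\sum_{l\geq1}a_l(\varepsilon)e^{il\theta}$ and set
\[
 v_0=\sqrt{2k}\;b\sum_{l\geq1}a_l(\varepsilon)\,e^{il\theta-\sqrt l\,kr}.
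\]
Since $\gamma w=\alpha b$, the trace of $w+\mathcal Lv_0$ is $\sqrt{2k}\,bF^\varepsilon$. Also $-\partial_rv_0=k\sqrt{2k}\,b\,\Lambda F^\varepsilon$ at $r=0$. By \eqref{eq:collar} and Lemma~\ref{lem:cell},
\begin{align*}
 \Res(w+\mathcal Lv_0)&=g+k\sqrt{2k}\,b\,(\Lambda F^\varepsilon-V^\varepsilon F^\varepsilon)-\frac{2\beta b}{\sqrt{2k}}F^\varepsilon
 =g-\frac{2\beta b}{\sqrt{2k}}e^{i\theta}+O_*(k^{-1}),\\
 \Res(\tilde gz_k)&=-g\Big(1+\zeta(V^\varepsilon-1)+\frac{\zeta m}k+\frac{\zeta\beta}{k^2}\Big)
 =-g+\frac{\alpha g}{\sqrt{2k}}\big(e^{i\theta}+e^{-i\theta}\big)+O_*(k^{-1}).
\end{align*}
Let $R_k=O_*(k^{-1})$ be the sum of the two remainders and let $p=\alpha g-2\beta b$. Define
\[
 v_1=\frac{p}{\sqrt{2k}}\,re^{i\theta-kr},\qquad
 v_2=\frac{\alpha g}{\sqrt{2k}}\,\frac{\sin kr}{k}\,e^{-i\theta},\qquad
 v_3=R_k\,re^{-kr}.
\]
These functions vanish at $r=0$, and their normal derivatives cancel the remaining terms. Thus
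\[
 \Psi_k=w+\tilde gz_k+\mathcal L(v_0+v_1+v_2+v_3)
\]
satisfies $\Res(\Psi_k)=0$ on $B$, and its trace vanishes outside $B$.

\emph{The equation.} We have $a_1=1$, and $a_l(\varepsilon)=O(k^{-1/2})$ in $C^2$ for $l\geq2$. This gives the first part of \eqref{eq:goal}. The operator $i\partial_t+\partial_r^2$ annihilates $e^{il\theta-\sqrt l\,kr}$ and $e^{-i\theta}\sin kr$, and it maps $re^{i\theta-kr}$ to $-2ke^{i\theta-kr}$. Moreover $L_r-L_0=O(r)$, $\partial_tR_k=O(k)$ and $\|r^je^{-kr}\|_{L^2(0,\infty)}=O(k^{-j-1/2})$. Hence \eqref{eq:collar} yields, in $\Hi^N$,
\begin{gather*}
 P\mathcal Lv_0=J_k(0,\,ib'-L_0b)+O(k^{-1/2}),\qquad
 P\mathcal Lv_1=J_k(0,-p)+O(k^{-1/2}),\\
 P\mathcal L(v_2+v_3)=O(k^{-1/2}),\qquad P(\tilde gz_k)=o(1).
\end{gather*}
By the choice of $\beta$ one has $L_0b+p=(H_\partial+Q)b+\alpha\,\partial_\nu w$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Fast control of the surface component}

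\begin{proposition}\label{prop:fast}
Let $G$ be a unitary operator on $L^2(\Gamma)$. For every frame $(w,b)$ in $\widehat\Hi$ and every $\delta>0$ there is $\tau\in(0,\delta)$ such that
\[
 c_{s,s+\tau}\big((w,b),(w,Gb)\big)<\delta\qquad\text{for all }s .
\]
\end{proposition}
\begin{proof}
Let $\mathcal G$ be the set of unitary operators with this property. By \eqref{eq:triangle} and the Lipschitz property, it is a semigroup, closed in the unitary group for the strong topology. To check that $G\in\mathcal G$ we may assume that $w$ and $b$ are smooth, with compact supports in the interior of $\Omega$ and in $D$. We apply Proposition~\ref{prop:layer} with $\alpha=0$ and $w$ constant in time, which contributes at most $\tau\|Hw\|_2$. The bounds below do not depend on $s$, and we write them for $s=0$. Identify $L^2(\Gamma)$ with $L^2(\R^n)$ by means of the chart of Lemma~\ref{lem:chart} and the square root of the volume density.

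\emph{Phases.} For real $f\in C^\infty(\R^n)$ take $Q=-f/\tau$ and the curve $e^{itf/\tau}b$ on $[0,\tau]$. The cost is $O(\tau)$, so $e^{if}\in\mathcal G$.

\emph{Dilations.} Let $\mathsf D_\lambda b=\lambda^{-n/2}b(\cdot/\lambda)$ and $\kappa\in\R$. By Lemma~\ref{lem:chart}, the curve $a(\sigma)=\mathsf D_{e^{\kappa\sigma}}b$, viewed in $L^2(\Gamma)$, solves $a'+\kappa\nabla\phi\cdot\nabla a+\frac\kappa2(\operatorname{div}\nabla\phi)a=0$. With $Q=-\kappa^2|\nabla\phi|^2/(4\tau^2)$ it follows that
\[
 (i\partial_t-H_\partial-Q)\big(e^{i\kappa\phi/2\tau}a(t/\tau)\big)=-e^{i\kappa\phi/2\tau}H_\partial a(t/\tau).
\]
So passing from $e^{i\kappa\phi/2\tau}b$ to $e^{i\kappa\phi/2\tau}\mathsf D_{e^\kappa}b$ in time $\tau$ costs $O(\tau)$. The phases can be inserted and removed by the previous step. Hence $\mathsf D_\lambda\in\mathcal G$ for all $\lambda>0$.

\emph{The Fourier transform.} Let $\mathcal N=-\sum_j\partial_{x_j}^2+|x|^2-n$. The curve $e^{-i\sigma\mathcal N}b$, $0\leq\sigma\leq\pi/4$, is smooth in the Schwartz space and joins $b$ to its Fourier transform $\mathcal Fb$. Cutting it off at a large radius gives a smooth compactly supported curve $a$, starting at $b$, for which $\int\|ia'-\mathcal Na\|_2$ and $\|a(\pi/4)-\mathcal Fb\|_2$ are as small as we wish. Take $Q=\lambda^{-4}|x|^2-n\lambda^{-2}$. As $\lambda\to0$, the coefficients of $\lambda^2\mathsf D_\lambda^{-1}(H_\partial+Q)\mathsf D_\lambda$ converge locally uniformly to those of $\mathcal N$. The curve $\mathsf D_\lambda a(t/\lambda^2)$ therefore joins $\mathsf D_\lambda b$ to $\mathsf D_\lambda a(\pi/4)$ in time $\pi\lambda^2/4$, with cost at most $\int\|ia'-\mathcal Na\|_2+o(1)$. Composing with two dilations, $\mathcal F\in\mathcal G$.

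\emph{Conclusion.} Since $\mathcal F^4=\I$, the set $\mathcal G$ contains the closed group $\mathcal G_0$ generated by $\mathcal F$ and the phases. Let $\mathfrak g$ be the set of bounded self-adjoint $M$ such that $e^{i\sigma M}\in\mathcal G_0$ for all $\sigma\in\R$. It is a real vector space by Trotter's formula. It is closed under bounded strong limits and invariant under conjugation by $\mathcal G_0$. It contains $\cos(y\cdot x+c)$ for all $y\in\R^n$ and $c\in\R$. Conjugating by $\mathcal F$, and by $e^{if(-i\partial_x)}$ with $f$ a real quadratic form, we see that it contains all the operators $\cos(y\cdot x-iy'\cdot\partial_x+c)$. Their real span is the self-adjoint part of the $*$-algebra spanned by the Weyl operators, which is irreducible. By Kaplansky's density theorem $\mathfrak g$ contains every bounded self-adjoint operator. Hence $\mathcal G_0$ is the whole unitary group.
\end{proof}

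\section{Relaxation}\label{sec:relax}

We return to arbitrary $d\geq1$ and show that the bound on the norm is the only constraint which self-adjointness imposes on weak limits.

\begin{theorem}\label{thm:relax}
Let $W$ be a contractive relaxed solution on $[0,T]$ with values in $N$-frames. There are regular controls $u_j$ and frames $X_j$ with $\limsup\|X_j\|\leq1$ such that $U_{u_j}(t,0)X_j\to W(t)$ weakly for every $t\in[0,T]$.
\end{theorem}
\begin{proof}
Let $\Gamma'=D\smallsetminus\{x=0\}$ if $d\geq2$, and $\Gamma'=\Gamma$ if $d=1$. Let $w$ be a polynomial in $t$ with coefficients in $\mathcal E(\Gamma')^N$, and put $f=\gamma w$ and $g=\partial_\nu w$. The probability which has to be stored is described by the Hermitian $N\times N$ matrix
\[
 \Sigma(t)=\I-w(t)^\dagger w(t)-i\int_0^t\big(w^\dagger Pw-(Pw)^\dagger w\big)\,\dd\sigma .
\]
By Green's formula,
\begin{equation}\label{eq:flux}
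 i\Sigma'=f^\dagger g-g^\dagger f .
\end{equation}

\emph{Claim.} Suppose that $\Sigma>0$ on $[0,T]$, and let $0=t_0<\dots<t_M=T$. Then there are sequences of regular controls $u_k$ and frames $X_k$, with $X_k^\dagger X_k\to\I$, such that every weak limit point of $U_{u_k}(t_l,0)X_k$ lies within $\int_0^T\|Pw\|_2$ of $w(t_l)$, for each $l$.

The claim implies the theorem. Indeed, for $\delta\in(0,1)$ the polynomials given by Lemma~\ref{lem:smooth} for $(1-\delta)W$ eventually satisfy $\Sigma>0$. The weak topology is metrisable on bounded sets, so a diagonal argument gives the convergence on a dense set of times. By \eqref{eq:relaxed} it extends to all times.

\medskip
\emph{Proof of the claim for $d\geq2$.} Choose a real $\alpha_0\in C_c^\infty(\Gamma')$ equal to $1$ on the support of $f$, and an orthonormal $N$-frame $e$ in $C_c^\infty(D\smallsetminus\supp\alpha_0)$. For a large constant $\lambda$ put
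\[
 \alpha=\lambda\alpha_0,\qquad b=\lambda^{-1}f+e\,\big(\Sigma-\lambda^{-2}f^\dagger f\big)^{1/2}.
\]
Then $\xi=(w,b)$ is a smooth curve in $\mathcal D_\alpha^N$, with $b^\dagger b=\Sigma$ and $\xi(0)^\dagger\xi(0)=\I$. Let $y=ib'-H_\partial b-\alpha g$. By \eqref{eq:flux}, $b^\dagger y$ is Hermitian. Therefore the self-adjoint finite rank operator
\[
 \mathsf M=y\Sigma^{-1}b^\dagger+b\Sigma^{-1}y^\dagger-b\Sigma^{-1}(b^\dagger y)\Sigma^{-1}b^\dagger
\]
satisfies $\mathsf Mb=y$. It is bounded uniformly in $t$. With $\mathcal A=\mathcal A_{\alpha,0}$ we obtain
\begin{equation}\label{eq:xi}
 i\xi'=\mathcal A\xi+(0,\mathsf Mb)+(Pw,0).
\end{equation}

We now alternate the two propositions of Section~\ref{sec:surface}. Fix $\delta>0$ and a finite subset of $\mathcal D_\alpha^N$ containing, for each $t$, a frame $\eta$ with $\|\eta-\mathcal A\xi(t)\|_2\leq\delta$. For small $h$ put $\xi_h=\xi(t)-ih\eta$ and $\tilde\xi_h=(\I\oplus e^{-ih\mathsf M(t)})\xi_h$. By Proposition~\ref{prop:fast} there is $\tau<h^2$ such that
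\[
 c_{t+h-\tau,\,t+h}(\xi_h,\tilde\xi_h)<h^2 .
\]
Proposition~\ref{prop:layer}, applied to the segment $\sigma\mapsto\xi(t)-i(\sigma-t)\eta$, gives
\[
 c_{t,\,t+h-\tau}(\xi(t),\xi_h)\leq\delta h+O(h^2).
\]
By \eqref{eq:xi}, $\|\tilde\xi_h-\xi(t+h)\|_2\leq h\|Pw(t)\|_2+\delta h+O(h^2)$. The remainders are uniform in $t$. Sum these bounds by means of \eqref{eq:triangle}, and let first $h$ and then $\delta$ tend to zero. This gives
\[
 c_{t_l,t_{l+1}}\big(\xi(t_l),\xi(t_{l+1})\big)\leq\int_{t_l}^{t_{l+1}}\|Pw\|_2\,\dd t .
\]
The claim follows with $X_k=J_k(0)\xi(0)$, since $J_k(t_l)\xi(t_l)\to w(t_l)$ weakly.

\medskip
\emph{Proof of the claim for $d=1$.} Here the probability is stored in highly excited modes. By scaling we may take $\Omega=[0,\pi]$ and $\Gamma=\{0\}$. Then $f$ and $g$ are rows of $N$ numbers. Let the matrix $a(t)$ solve
\[
 ia'=-(a^\dagger)^{-1}g^\dagger f,\qquad a(0)=\Sigma(0)^{1/2}.
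\]
By \eqref{eq:flux} one has $a^\dagger a=\Sigma$, so $a$ is smooth and invertible on $[0,T]$. Let $a_l$ be its rows, let $c_0=\sqrt{2/\pi}$, and put $(\alpha_1,\dots,\alpha_N)=c_0^{-1}ga^{-1}$. Then
\begin{equation}\label{eq:oned}
 g=c_0\sum_l\alpha_la_l,\qquad ia_l'+c_0\overline{\alpha_l}f=0 .
\end{equation}

For $k\in\mathbb N+\frac12$ let $k_l=3^lk\in\mathbb N+\frac12$, $1\leq l\leq N$. Let $\mathcal S$ be the set of the numbers $-k_l^2$, $k_l^2+k_j^2$, and $k_l^2-k_j^2$ with $l\neq j$. Neither $9^l+9^j$ nor, for $l>j$, $9^l-9^j$ is a square. So each positive $\omega\in\mathcal S$ has $\sqrt\omega=\mu k$, with $\mu$ in a fixed finite set of irrational numbers. By Weyl's equidistribution theorem there are $c>0$ and infinitely many $k$ such that $|\cos(\pi\sqrt\omega)|\geq c$ for all of them. We use only these $k$. The functions
\[
 Y_\omega(x)=\frac{\sin(\sqrt\omega(\pi-x))}{\sqrt\omega\cos(\pi\sqrt\omega)}\quad(\omega\in\mathcal S),
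 \qquad
 y_l(x)=-\frac{(\pi-x)\sin k_lx}{\pi k_l}
\]
are then uniformly $O(1/k)$, also for $\omega<0$. They vanish at $\pi$ and have normal derivative $1$ at $0$. Moreover $Y_\omega''+\omega Y_\omega=0$, $y_l''+k_l^2y_l=c_0^2\cos k_lx$ and $y_l(0)=0$.

Take $u=2\Re\sum_l\alpha_le^{ik_l^2t}$ and $\Psi^0=w+c_0\sum_le^{-ik_l^2t}\cos(k_lx)\,a_l$. By the first equation in \eqref{eq:oned},
\[
 \partial_\nu\Psi^0-u\gamma\Psi^0=-\sum_l\overline{\alpha_l}f\,e^{-ik_l^2t}-\sum_{\omega\in\mathcal S}p_\omega e^{-i\omega t}
\]
at $x=0$, where the rows $p_\omega(t)$ are smooth and do not depend on $k$. Put
\[
 \Psi^1=\Psi^0+\sum_le^{-ik_l^2t}y_l\,\overline{\alpha_l}f+\sum_{\omega\in\mathcal S}e^{-i\omega t}Y_\omega\,p_\omega .
\]
By the second equation in \eqref{eq:oned}, $P\Psi^1=Pw+O(1/k)$. The residual $R=\partial_\nu\Psi^1-u\gamma\Psi^1$ at $x=0$ satisfies $R=O(1/k)$ and $R'=O(k)$. Hence $\Psi_k=\Psi^1+x(1-x/\pi)e^{-kx}R$ satisfies both boundary conditions exactly, and $P\Psi_k=Pw+O(k^{-1/2})$ in $\Hi^N$. Also $\Psi_k(t)\to w(t)$ weakly and $\Psi_k(0)^\dagger\Psi_k(0)\to\I$. The claim follows from Lemma~\ref{lem:stab} with $B=\Gamma$, applied on each $[t_l,t_{l+1}]$.
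\end{proof}

Weak convergence will be turned into strong convergence as follows. If $\Phi_j\to\Phi$ weakly, $\limsup\|\Phi_j\|\leq1$ and $\|\Psi\|=1$, then
\begin{equation}\label{eq:weakstrong}
 \limsup\|\Phi_j-\Psi\|^2\leq2-2\Re\langle\Psi,\Phi\rangle\leq2\|\Phi-\Psi\| .
\end{equation}
Let $\Rc_T$ be the closure in $\Un$ of the set of propagators $U_u(T,0)$ of regular controls on $[0,T]$.

\begin{corollary}\label{cor:relax}
A curve $W:[0,T]\to\mathcal B(\Hi)$ is a relaxed propagator if and only if there are regular controls $u_j$ such that $U_{u_j}(t,0)\to W(t)$ weakly for every $t$. A unitary operator belongs to $\Rc_T$ if and only if it equals $W(T)$ for some relaxed propagator $W$.
\end{corollary}
\begin{proof}
Let $W$ be a relaxed propagator and let $X$ consist of the first $N$ vectors of an orthonormal basis. Apply Theorem~\ref{thm:relax} to $WX$. By \eqref{eq:weakstrong}, $X_j\to X$ in norm, so $U_{u_j}(t,0)X\to W(t)X$ weakly. By \eqref{eq:relaxed} this convergence is uniform in $t$, and a diagonal argument in $N$ gives the required sequence.

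Conversely, by \eqref{eq:relaxed} and the Arzel\`a--Ascoli theorem, every sequence of propagators has a subsequence which converges weakly, at all times, to a relaxed propagator. The last statement follows because the weak and strong topologies agree on $\Un$.
\end{proof}

\section{The controllability problem}\label{sec:control}

By the results of Section~\ref{sec:relax}, approximate controllability is a question about a linear equation with a convex constraint. We solve it first, and then pass to exact controllability.

\subsection{Approximate controllability and minimal time}

\begin{theorem}\label{thm:approx}
Let $G\in\Un$, let $X$ be an orthonormal frame and let $\epsilon>0$. For every sufficiently large $T$ there is a regular control such that $\|(U_u(T,0)-G)X\|<\epsilon$.
\end{theorem}
\begin{proof}
Let $A$ be the m-sectorial operator of the form $h_0(\Psi,\Phi)-i\langle\gamma\Psi,\gamma\Phi\rangle$ on $\Hi^+$. It has compact resolvent and $\Im\langle\Phi,A\Phi\rangle=-\|\gamma\Phi\|^2$. So $C(t)=e^{-itA}$ is a contraction semigroup, and it is a relaxed propagator because $A\subset S^\dagger$. An eigenfunction with real eigenvalue would have zero Cauchy data on $\Gamma$, which unique continuation excludes. The generator thus has no spectrum on the imaginary axis, and $C(t)\to0$ strongly by \cite{AB}.

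Put $W(t)=C(t)X+\overline{C(T-t)}GX$ and $\delta=\|C(T/2)X\|+\|\overline{C(T/2)}GX\|$. Then $W/(1+\delta)$ is contractive, and its endpoints are within $2\delta$ of $X$ and $GX$. Since $\delta\to0$ as $T\to\infty$, the result follows from Theorem~\ref{thm:relax} and from \eqref{eq:weakstrong} at both endpoints.
\end{proof}

We now fix the time. Define
\[
 \ell(T)=\inf\Big\{\int_0^T\|ie'-Se\|\,\dd t:\ e\in C^1([0,T];\dom S),\ \|e(t)\|=1\Big\}.
\]
This non-decreasing function measures how badly the Schr\"odinger equation must be violated by a state which never feels the control.

\begin{theorem}\label{thm:time}
For $T>0$ and unit vectors $\Psi_0,\Psi_T\in\Hi$ the following are equivalent.
\begin{enumerate}
\item $\inf_u\|U_u(T,0)\Psi_0-\Psi_T\|=0$, the infimum being taken over regular controls.
\item A contractive relaxed solution on $[0,T]$ joins $\Psi_0$ to $\Psi_T$.
\item $|\langle\Phi(T),\Psi_T\rangle-\langle\Phi(0),\Psi_0\rangle|\leq\int_0^T\|P\Phi\|\,\dd t$ for all $\Phi\in C^1([0,T];\dom S)$.
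\end{enumerate}
They hold for all pairs of unit vectors if and only if $\ell(T)\geq\pi$.
\end{theorem}
\begin{proof}
A relaxed solution satisfies $\frac{\dd}{\dd t}\langle\Phi,w\rangle=\langle-iP\Phi,w\rangle$, so \textit{(i)} implies \textit{(iii)}. Theorem~\ref{thm:relax} and \eqref{eq:weakstrong} show that \textit{(ii)} implies \textit{(i)}. Assume \textit{(iii)}. The Hahn--Banach theorem in $L^1(0,T;\Hi)$ gives $w$ in the unit ball of $L^\infty(0,T;\Hi)$ such that
\[
 \int_0^T\langle-iP\Phi,w\rangle\,\dd t=\langle\Phi(T),\Psi_T\rangle-\langle\Phi(0),\Psi_0\rangle .
\]
Take $\Phi(t)=a(t)\Phi_0$ with $a$ scalar and $\Phi_0\in\dom S$. It follows that $w$ has a weakly continuous representative which satisfies \eqref{eq:relaxed} and has the prescribed endpoints. This is \textit{(ii)}.

Condition \textit{(iii)} holds for all pairs exactly when
\begin{equation}\label{eq:dual}
 \|\Phi(0)\|+\|\Phi(T)\|\leq\int_0^T\|P\Phi\|\,\dd t\qquad\text{for all }\Phi .
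\end{equation}
Let $\varrho=\|\Phi\|$. Since $S$ is symmetric, $|\varrho'|\leq\|P\Phi\|$ almost everywhere, so \eqref{eq:dual} is automatic if $\Phi$ vanishes somewhere. Otherwise write $\Phi=\varrho e$ and $\vartheta(t)=\int_0^t\|Pe\|$. As $\Re\langle ie,Pe\rangle=0$,
\[
 \|P\Phi\|^2=(\varrho')^2+\varrho^2(\vartheta')^2 .
\]
So the right-hand side of \eqref{eq:dual} is the length of the plane curve with polar coordinates $(\varrho,\vartheta)$. If $\vartheta(T)\geq\pi$, integrating the derivative of $-\varrho\cos(\min\{\vartheta,\pi\})$ gives \eqref{eq:dual}. If some $e$ has $\vartheta(T)=2\vartheta_0<\pi$, take $\varrho=1/\cos(\vartheta-\vartheta_0)$. The curve is then a segment of length $2\tan\vartheta_0<2/\cos\vartheta_0$, and \eqref{eq:dual} fails.
\end{proof}

\begin{definition}
The \emph{minimal times} for states and for operators are
\[
 \Tst=\inf\{T:\ell(T)\geq\pi\},\qquad\Top=\inf\{T:\Rc_T=\Un\}.
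\]
\end{definition}

By Theorem~\ref{thm:time}, $\Tst\leq\Top$. Since $e^{-i\sigma H_0}\Rc_T\subset\Rc_{T+\sigma}$, one has $\Rc_T=\Un$ for all $T>\Top$.

\begin{remark}\label{rem:lower}
The test curves $e(t)=e^{-i\lambda t}\Phi$ give a speed limit of Mandelstam--Tamm type \cite{MT}:
\[
 \Tst\geq\frac{\pi}{\inf\{\|(S-\lambda)\Phi\|:\lambda\in\R,\ \Phi\in\dom S,\ \|\Phi\|=1\}} .
\]
Thus $\Tst$ is always positive. If $\Omega$ contains a Euclidean ball of radius $R$, scaling gives $\Tst\geq c_dR^2$. If $\Omega$ is a two-dimensional sphere with a small cap removed, cut-off spherical harmonics concentrating on a great circle give $\Tst=\infty$. A uniform time therefore requires a geometric hypothesis.
\end{remark}

\begin{proposition}\label{prop:uniform}
If a relaxed propagator $C$ satisfies $\|C(\tau)\|\leq1/3$, then $\Top\leq3\tau$. Moreover, $\Top<\infty$ if and only if $\|C(\tau)\|<1$ for some relaxed propagator $C$ and some $\tau$.
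\end{proposition}
\begin{proof}
Let $K=C(\tau)$ and $G\in\Un$. The contractive solutions $C(t)$ and $\overline{C(\tau-t)}G$ join $\I$ to $K$ and $\overline KG$ to $G$. By a Neumann series, the equations
\[
 X+\overline KY=K,\qquad KX+Y=\overline KG
\]
have a solution with $\|X\|,\|Y\|\leq1/2$. Then $C(t)X+\overline{C(\tau-t)}Y$ is contractive and joins $K$ to $\overline KG$. Concatenating the three pieces, $G\in\Rc_{3\tau}$ by Corollary~\ref{cor:relax}.

If only $\|K\|<1$, then concatenating $C(t),C(t)K,C(t)K^2,\dots$ reduces the norm below $1/3$. Conversely, if $\Rc_T=\Un$, the mean of two relaxed propagators ending at $\I$ and $-\I$ ends at $0$.
\end{proof}

\subsection{The escape condition}

For exact controllability we need the high energy states to be able to leave through $\Gamma$ quickly.

\begin{assumption}\label{ass:escape}
For every $\tau>0$ there is a relaxed propagator $C$ on $[0,\tau]$ such that $C(\tau)$ is compact and $\|C(\tau)\|<1$.
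\end{assumption}

\begin{proposition}\label{prop:escape}
Assumption~\ref{ass:escape} holds in each of the following cases.
\begin{enumerate}
\item $\Omega\subset\R^d$, $d\geq2$, has connected boundary and $\Gamma=\partial\Omega$.
\item $\Omega$ is an interval.
\item $\Omega$ is contained in a compact connected Riemannian manifold $\tilde\Omega$ of the same dimension, with smooth or empty boundary, such that $\partial\Omega\smallsetminus\Gamma\subset\partial\tilde\Omega$, and waves are observable from $\omega=\tilde\Omega\smallsetminus\Omega$. That is, there are $T_0$ and $C_0$ such that all finite energy solutions of the Dirichlet wave equation on $\tilde\Omega$ satisfy
\[
 \|\partial_tv(0)\|^2+\|\dd v(0)\|^2\leq C_0\int_0^{T_0}\|1_\omega\partial_tv\|^2\,\dd t .
\]
\end{enumerate}
\end{proposition}

The inequality in \textit{(iii)} holds when $\omega$ satisfies the geometric control condition \cite{RT,BLR}. This covers every non-trapping manifold with connected boundary $\Gamma=\partial\Omega$. It also covers a Euclidean domain with a strictly convex hole, controlled from its outer boundary.

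\begin{proof}
In case \textit{(i)} let $\tilde\Omega=\R^d$. In case \textit{(ii)} take $\Omega=[0,L]$, $\Gamma=\{L\}$ and $\tilde\Omega=[0,\infty)$. In all three cases let $\tilde H$ be the Dirichlet Laplacian of $\tilde\Omega$. Functions in $H^1_0(\tilde\Omega)$ restrict to elements of $\Hi^+$. Green's formula therefore shows that extension by zero maps $\dom S$ into $\dom\tilde H$ and intertwines the two operators.

Hence $C(t)=1_\Omega e^{-it\tilde H}1_\Omega$ is a relaxed propagator. The modulus of its kernel is $(4\pi t)^{-d/2}$ in case \textit{(i)}, and $2(4\pi t)^{-1/2}|\sin(xy/2t)|$ in case \textit{(ii)}. So $C(t)$ is Hilbert--Schmidt, with
\begin{equation}\label{eq:HS}
 \|C(t)\|\leq\frac{|\Omega|}{(4\pi t)^{d/2}}\quad\text{in case \textit{(i)}},\qquad
 \|C(t)\|\leq\frac{L^3}{3\sqrt{4\pi}\,t^{3/2}}\quad\text{in case \textit{(ii)}}.
\end{equation}
If its norm were $1$ it would be attained, so that both $\Phi$ and $e^{-it\tilde H}\Phi$ would be supported in $\Omega$ for some $\Phi\neq0$. This is impossible, because the second function is real analytic.

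In case \textit{(iii)}, observability gives $\|\Phi\|^2\leq C_0\int_0^{T_0}\|1_\omega e^{it\tilde H^{1/2}}\Phi\|^2\,\dd t$. For $\lambda>0$ one has $\|(e^{it\tilde H^{1/2}}-e^{it\sqrt\lambda})\Phi\|\leq t\lambda^{-1/2}\|(\tilde H-\lambda)\Phi\|$. Therefore
\begin{equation}\label{eq:resolvent}
 \|\Phi\|^2\leq C_1|\lambda|^{-1}\|(\tilde H-\lambda)\Phi\|^2+C_1\|1_\omega\Phi\|^2,\qquad|\lambda|\geq1,
\end{equation}
the case $\lambda\leq-1$ being trivial. Let $\mathsf G(t)=\int_0^te^{i\sigma\tilde H}1_\omega e^{-i\sigma\tilde H}\dd\sigma$, so that $0\leq\mathsf G(t)\leq t$. Since $1_\Omega1_\omega=0$,
\[
 C_\tau(t)=1_\Omega\,e^{-it\tilde H}\big(\I-\mathsf G(t)/\tau\big)1_\Omega
\]
is a relaxed propagator on $[0,\tau]$.

Fix a non-zero $\varphi\in C_c^\infty((0,1);[0,1])$ and let $\Phi_j$ be a weakly null sequence of unit vectors. The functions $v_j(\lambda)=\int e^{it(\lambda-\tilde H)}\varphi(t/\tau)\Phi_j\,\dd t$ are bounded and tend to zero in norm for each $\lambda$, because $\tilde H$ has compact resolvent. Apply \eqref{eq:resolvent} to $v_j(\lambda)$ for $|\lambda|\geq R$, and use Plancherel's theorem. This gives
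\[
 \tau\|\varphi\|_{L^2}^2\leq o(1)+\frac{C_1\|\varphi'\|^2_{L^2}}{R\tau}+C_1\langle\Phi_j,\mathsf G(\tau)\Phi_j\rangle .
\]
Letting $j$ and then $R$ tend to infinity, we see that the essential spectrum of $\mathsf G(\tau)/\tau$ lies in $[c,1]$, with $c>0$ independent of $\tau$.

Moreover, $\mathsf G(\tau)$ is injective. Indeed, $1_\omega e^{-it\tilde H}\Phi$ is holomorphic for $\Im t<0$, so if it vanishes on $[0,\tau]$ it vanishes for all $t$. Every eigencomponent of $\Phi$ then vanishes on $\omega$, and $\Phi=0$ by unique continuation. Thus $\|C_\tau(\tau)\|<1$, and the essential norm of $C_\tau(\tau)$ is at most $1-c$.

Finally, let $t_j=\tau(1-2^{-j})$ and $C(0)=\I$, and define $C(t)=C_{t_{j+1}-t_j}(t-t_j)\,C(t_j)$ on $[t_j,t_{j+1}]$. By \eqref{eq:relaxed}, $C(t)$ has a weak limit $C(\tau)$, and $\|C(\tau)\Phi\|\leq\|C(t_j)\Phi\|$ for all $j$ and $\Phi$. Hence $\|C(\tau)\|<1$ and its essential norm is at most $(1-c)^j$ for every $j$.
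\end{proof}

\subsection{Exact controllability}

We can now state the main result of this article.

\begin{theorem}\label{thm:exact}
Suppose that Assumption~\ref{ass:escape} holds. Then $0<\Tst\leq\Top<\infty$, and:
\begin{enumerate}
\item For every $T>\Top$ and every unitary operator $G$ on $L^2(\Omega)$ there is an admissible control such that $U_u(T,0)=G$.
\item For every $T>\Tst$ and all unit vectors $\Psi_0,\Psi_T\in L^2(\Omega)$ there is an admissible control such that $U_u(T,0)\Psi_0=\Psi_T$.
\end{enumerate}
For $T<\Top$ and $T<\Tst$, respectively, even the approximate versions of these statements fail.
\end{theorem}

The key step is to show that $\Rc_\tau$ has non-empty interior for every $\tau>0$. We first need two auxiliary results, for which we work in the interaction picture. A \emph{path} is a curve $e^{itH_0}W(t)$, where $W$ is a relaxed solution with values in $\mathcal B(\Hi)$. Constant curves are paths. Paths can be added, concatenated and multiplied on the right by constant operators.

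From now on Assumption~\ref{ass:escape} is in force. On every interval $[a,b]$ the relaxed solutions $C(t-a)e^{-iaH_0}$ and $\overline{C(b-t)}e^{-ibH_0}$ give contractive paths
\begin{equation}\label{eq:Cpm}
 C_+\ \text{ from }\I\text{ to }K_+,\qquad C_-\ \text{ from }K_-\text{ to }\I,\qquad K_\pm\text{ compact},\quad\|K_\pm\|<1 .
\end{equation}

\begin{lemma}\label{lem:linear}
Fix an interval.
\begin{enumerate}
\item There are a path $\Xi$ from $0$ to $\I$ and compact operators $K_1,K_2$ such that $\|\Xi(t)Y\|\leq\|Y\|+\|K_1Y\|+\|K_2Y\|$ for all $t$ and all $Y\in\mathcal B(\Hi)$.
\item If $\|X\|<1$, then for every $G$ in a neighbourhood of $\I$ in $\Un$ there is a contractive path from $X$ to $XG$.
\end{enumerate}
\end{lemma}
\begin{proof}
For \textit{(i)} take $\Xi=(C_--C_+K_-)(\I-K_+K_-)^{-1}$. It has the form $C_-(\I+K_1)+C_+K_2$ with $K_1,K_2$ compact.

For \textit{(ii)} choose an integer $M$ with $\|X\|+2/M<1$. Divide the interval into $M$ pieces, and let $\Xi_0,\dots,\Xi_{M-1}$ be the paths given by \textit{(i)} on them. Put $Y=X(G-\I)/M$, and on the $j$-th piece use the path $X+jY+\Xi_j(t)Y$. By convexity $\|X+jY\|\leq\|X\|$, and $\|Y\|\leq2/M$. Finally, $\|KY\|\to0$ as $G\to\I$ in $\Un$, for each of the finitely many compact operators $K$ involved.
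\end{proof}

For an operator $Z$ we write $\Re Z=(Z+Z^\dagger)/2$ and $\Im Z=(Z-Z^\dagger)/2i$.

\begin{lemma}\label{lem:real}
Let $K_\pm$ be compact operators with $\|K_\pm\|\leq\kappa$, and let $\delta>0$. On every interval $[a,b]$ there is a path $Z$ such that
\[
 Z(a)=K_+,\qquad\Re Z(t)\leq\kappa+\delta\ \text{ for all }t,\qquad\|\Re(Z(b)-K_-)\|\leq\delta .
\]
\end{lemma}
\begin{proof}
Let $Y_\pm=(2\kappa-2\Re K_\pm)^{1/2}$. Their difference is compact. We first construct a path $Y$ with $Y(a)=Y_+$, with $Y(b)$ as close to $Y_-$ as we wish, and such that
\begin{equation}\label{eq:holder}
 \|Y(t)-Y(s)\|^2=o(|t-s|)\qquad\text{uniformly as }t-s\to0 .
\end{equation}
Approximate $Y_--Y_+$ by $FE^\dagger$, where $F$ and $E$ are $N$-frames. Take $\Xi$ from Lemma~\ref{lem:linear} on the middle third of $[a,b]$, and extend it by constants. The relaxed solution $e^{-itH_0}\Xi(t)F$ is norm continuous at $a$ and $b$. Let $w$ be one of its approximations from Lemma~\ref{lem:smooth}, and put
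\[
 Y(t)=Y_++\Big(e^{itH_0}w(t)-e^{iaH_0}w(a)+i\int_a^te^{i\sigma H_0}Pw(\sigma)\,\dd\sigma\Big)E^\dagger .
\]
By Duhamel's formula this is a path, and $Y(b)$ is close to $Y_++FE^\dagger$. The coefficients of the polynomial $w$ lie in $\Hi^+=\dom H_0^{1/2}$. On this space $\|(e^{ihH_0}-\I)\Phi\|^2=o(h)$, by the spectral theorem and dominated convergence. This proves \eqref{eq:holder}.

Now take a partition $(t_j)$ of $[a,b]$. Define a path $Z$ by $Z(a)=K_+$ and
\[
 Z(t)=Z(t_j)-\big(Y(t)-Y(t_j)\big)Y(t_j)^\dagger,\qquad t_j\leq t\leq t_{j+1}.
\]
The operator $2\Re Z+YY^\dagger$ equals $2\kappa$ at $a$. Between $t_j$ and $t$ it increases by
\[
 \big(Y(t)-Y(t_j)\big)\big(Y(t)-Y(t_j)\big)^\dagger .
\]
By \eqref{eq:holder} it stays arbitrarily close to $2\kappa$ if the partition is fine. Both estimates follow, because $YY^\dagger\geq0$ and $2\kappa-Y_-^2=2\Re K_-$.
\end{proof}

\begin{proposition}\label{prop:open}
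For every $\tau>0$ the set $\Rc_\tau$ has non-empty interior in $\Un$.
\end{proposition}
\begin{proof}
Divide $[0,\tau]$ into five consecutive intervals $I_1,\dots,I_5$. Take $C_+$ on $I_1$ and $C_-$ on $I_5$ as in \eqref{eq:Cpm}, and let $\kappa=\max\|K_\pm\|<1$. Take $\Xi$ on $I_3$ as in Lemma~\ref{lem:linear}, and choose $\delta>0$ with
\[
 \kappa+\delta+\delta\sup\|\Xi\|<1 .
\]
Take $Z$ on $I_2$ as in Lemma~\ref{lem:real}. Let $Z_1$ be its final value and let $\Theta=\Im(Z_1-K_-)$. For small $\epsilon>0$ put
\[
 X_1=(1-\epsilon)\I+\epsilon Z_1,\qquad X_2=\big((1-\epsilon)\I+\epsilon K_-\big)e^{i\epsilon\Theta}.
\]
Then $\|X_2\|<1$ and $\|X_2-X_1\|\leq\epsilon\delta+O(\epsilon^2)$. Also, since $Z$ is bounded and $\Re Z\leq\kappa+\delta$,
\[
 \|(1-\epsilon)\I+\epsilon Z(t)\|\leq1-\epsilon(1-\kappa-\delta)+O(\epsilon^2).
\]
For $\epsilon$ small enough the paths
\[
 (1-\epsilon)\I+\epsilon C_+\ \text{ on }I_1,\qquad
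 (1-\epsilon)\I+\epsilon Z\ \text{ on }I_2,\qquad
 X_1+\Xi\,(X_2-X_1)\ \text{ on }I_3
\]
are therefore contractive, and together they join $\I$ to $X_2$. Fix such an $\epsilon$. For all $G$ near $\I$ in $\Un$, Lemma~\ref{lem:linear} gives a contractive path on $I_4$ from $X_2$ to $X_2G$. On $I_5$ we continue with $((1-\epsilon)\I+\epsilon C_-)e^{i\epsilon\Theta}G$, which ends at $e^{i\epsilon\Theta}G$. By Corollary~\ref{cor:relax}, $e^{-i\tau H_0}e^{i\epsilon\Theta}G\in\Rc_\tau$ for all these $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The inequalities follow from Remark~\ref{rem:lower} and Proposition~\ref{prop:uniform}. The propagator of an admissible control lies in $\Rc_T$, as one sees by setting the control to zero after $t_j$. The last assertion thus follows from the definition of $\Top$ and from Theorem~\ref{thm:time}.

Let $\mathcal O$ be the interior of $\{(T,G):G\in\Rc_T\}$ in $(0,\infty)\times\Un$. If $O\subset\Rc_\tau$ is open, then
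\begin{equation}\label{eq:cone}
 \{(T,G):T>\tau,\ e^{i(T-\tau)H_0}G\in O\}\subset\mathcal O .
\end{equation}
By Proposition~\ref{prop:open}, $\mathcal O$ contains pairs $(\tau,Z)$ with $\tau$ arbitrarily small. By Lemma~\ref{lem:speed}, these pairs tend to $(0,\I)$ as $\tau\to0$.

We claim that every $(T,G)\in\mathcal O$ is realised by an admissible control. Since $\mathcal O$ is open, we can choose $(\tau,Z)\in\mathcal O$ with $\tau<T/2$ and $(T-\tau,Z^{-1}G)\in\mathcal O$. In particular $Z^{-1}G\in\Rc_{T-\tau}$. Hence some regular control on $[0,T-\tau]$ has a propagator $U$ so close to $Z^{-1}G$ that $(\tau,GU^{-1})\in\mathcal O$. Repeat the argument with this new pair, and so on. We obtain times $t_j\uparrow T$ and a concatenation $u$ of regular controls such that
\[
 G\,U_u(t_j,0)^{-1}\in\Rc_{T-t_j}\qquad\text{for all }j .
\]
By Lemma~\ref{lem:speed} these operators tend to $\I$. So does $U_u(t,t_j)$, uniformly for $t\in[t_j,t_{j+1}]$. Hence $U_u(t,0)\to G$ in $\Un$ as $t\to T$, which proves the claim.

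If $T>\Top$, then \eqref{eq:cone} with $O=\Un$ gives $\{T\}\times\Un\subset\mathcal O$. This proves \textit{(i)}.

If $T>\Tst$, choose $(\tau,Z)\in\mathcal O$ with $T-\tau>\Tst$. By Theorem~\ref{thm:time}, a regular control on $[0,T-\tau]$ steers $\Psi_0$ to a unit vector $\Psi$ as close to $Z^{-1}\Psi_T$ as we wish. There is then a unitary $R$, close to $\I$ in norm, with $R\Psi=Z^{-1}\Psi_T$. We may thus assume that $(\tau,ZR)\in\mathcal O$. Realising $ZR$ in the remaining time proves \textit{(ii)}.
\end{proof}

\begin{corollary}\label{cor:euclid}
Every unitary operator on $L^2(\Omega)$ equals $U_u(T,0)$ for some admissible control in each of the following cases.
\begin{enumerate}
\item $\Omega\subset\R^d$, $d\geq2$, has connected boundary, $\Gamma=\partial\Omega$ and $T\geq|\Omega|^{2/d}$.
\item $\Omega$ is an interval of length $L$ and $T\geq\frac43L^2$.
\end{enumerate}
\end{corollary}
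\begin{proof}
By \eqref{eq:HS} and Proposition~\ref{prop:uniform}, $\Top\leq3^{1+2/d}(4\pi)^{-1}|\Omega|^{2/d}<|\Omega|^{2/d}$ in the first case, and $\Top\leq3(4\pi)^{-1/3}L^2<\frac43L^2$ in the second. Now apply Proposition~\ref{prop:escape} and Theorem~\ref{thm:exact}.
\end{proof}

\section{Conclusions and further work}\label{sec:concl}

Local self-adjoint boundary conditions can approximately do everything that unconstrained boundary data can do without exceeding the initial probability. Under the escape condition they produce every unitary operator exactly, in a time which depends only on the geometry. The price is paid in the size of the controls, which is not estimated here: we impose no bound on their amplitude or frequency, and for $d\geq2$ they depend on the point of $\Gamma$.

Several questions remain open. We do not know whether Assumption~\ref{ass:escape} is necessary for Theorem~\ref{thm:exact}, whether exact controllability holds at the critical times, or whether $\Tst=\Top$. It would be useful to know when smooth states can be connected exactly by controls which are smooth up to the final time. Finally, the connectedness of $\Gamma$ was used to move the stored probability along the boundary. Disconnected control regions, and the junction phases of the Quantum Circuits of \cite{Ba}, are not covered by our argument and are natural next cases.

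\begin{thebibliography}{99}\small

\bibitem{AB} W.~Arendt and C.J.K.~Batty. Tauberian theorems and stability of one-parameter semigroups. \emph{Trans. Amer. Math. Soc.}, 306:837--852, 1988.

\bibitem{BMS} J.M.~Ball, J.E.~Marsden and M.~Slemrod. Controllability for distributed bilinear systems. \emph{SIAM J. Control Optim.}, 20:575--597, 1982.

\bibitem{Ba} A.~Balmaseda. \emph{Quantum Control at the Boundary}. PhD thesis, Universidad Carlos III de Madrid, 2021. arXiv:2201.05480.

\bibitem{BLP1} A.~Balmaseda, D.~Lonigro and J.M.~P\'erez-Pardo. Quantum controllability on graph-like manifolds through magnetic potentials and boundary conditions. arXiv:2108.00495.

\bibitem{BLP2} A.~Balmaseda, D.~Lonigro and J.M.~P\'erez-Pardo. On global approximate controllability of a quantum particle in a box by moving walls. arXiv:2208.13475.

\bibitem{BLP3} A.~Balmaseda, D.~Lonigro and J.M.~P\'erez-Pardo. Global approximate controllability of quantum systems by form perturbations and applications. arXiv:2402.02955.

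\bibitem{BLR} C.~Bardos, G.~Lebeau and J.~Rauch. Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary. \emph{SIAM J. Control Optim.}, 30:1024--1065, 1992.

\bibitem{Be} K.~Beauchard. Local controllability of a 1-D Schr\"odinger equation. \emph{J. Math. Pures Appl.}, 84:851--956, 2005.

\bibitem{BL} K.~Beauchard and C.~Laurent. Local controllability of 1D linear and nonlinear Schr\"odinger equations with bilinear control. \emph{J. Math. Pures Appl.}, 94:520--554, 2010.

\bibitem{BL2} K.~Beauchard and C.~Laurent. Local exact controllability of the 2D-Schr\"odinger-Poisson system. \emph{J. \'Ec. polytech. Math.}, 4:287--336, 2017.

\bibitem{BP1} K.~Beauchard and E.~Pozzoli. Examples of small-time controllable Schr\"odinger equations. arXiv:2407.05698.

\bibitem{BP2} K.~Beauchard and E.~Pozzoli. Small-time approximate controllability of bilinear Schr\"odinger equations and diffeomorphisms. arXiv:2410.02383.

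\bibitem{BCCS} U.~Boscain, M.~Caponigro, T.~Chambrion and M.~Sigalotti. A weak spectral condition for the controllability of the bilinear Schr\"odinger equation with application to the control of a rotating planar molecule. \emph{Comm. Math. Phys.}, 311:423--455, 2012.

\bibitem{BDR} R.~Buffe, A.~Duca and T.~Robert. Low-regularity evolution and control for the nonlinear Schr\"odinger equation with singular bilinear interactions. arXiv:2611.33122.

\bibitem{BZ} N.~Burq and M.~Zworski. Geometric control in the presence of a black box. \emph{J. Amer. Math. Soc.}, 17:443--471, 2004.

\bibitem{Ch} T.~Chambrion. Periodic excitations of bilinear quantum systems. \emph{Automatica}, 48:2040--2046, 2012.

\bibitem{CMSS} T.~Chambrion, P.~Mason, M.~Sigalotti and U.~Boscain. Controllability of the discrete-spectrum Schr\"odinger equation driven by an external field. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:329--349, 2009.

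\bibitem{DS} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr. The Euler equations as a differential inclusion. \emph{Ann. of Math.}, 170:1417--1436, 2009.

\bibitem{DN} A.~Duca and V.~Nersesyan. Bilinear control and growth of Sobolev norms for the nonlinear Schr\"odinger equation. arXiv:2101.12103.

\bibitem{Ki} J.~Kisy\'nski. Sur les op\'erateurs de Green des probl\`emes de Cauchy abstraits. \emph{Studia Math.}, 23:285--328, 1964.

\bibitem{Le} G.~Lebeau. Contr\^ole de l'\'equation de Schr\"odinger. \emph{J. Math. Pures Appl.}, 71:267--291, 1992.

\bibitem{MT} L.~Mandelstam and I.~Tamm. The uncertainty relation between energy and time in non-relativistic quantum mechanics. \emph{J. Phys. (USSR)}, 9:249--254, 1945.

\bibitem{Ma} A.~Mantile. Stability and control of a 1D quantum system with confining time dependent delta potentials. arXiv:1006.3329.

\bibitem{Mi} L.~Miller. Controllability cost of conservative systems: resolvent condition and transmutation. \emph{J. Funct. Anal.}, 218:425--444, 2005.

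\bibitem{MN} M.~Morancey and V.~Nersesyan. Simultaneous global exact controllability of an arbitrary number of 1D bilinear Schr\"odinger equations. \emph{J. Math. Pures Appl.}, 103:228--254, 2015.

\bibitem{Ne} V.~Nersesyan. Small-time global exact controllability of nonlinear Schr\"odinger equations on the circle with bilinear controls. arXiv:2611.29575.

\bibitem{PP} K.~Pankrashkin and N.~Popoff. An effective Hamiltonian for the eigenvalue asymptotics of the Robin Laplacian with a large parameter. \emph{J. Math. Pures Appl.}, 106:615--650, 2016.

\bibitem{Pu} J.-P.~Puel. Local exact bilinear control of the Schr\"odinger equation. \emph{ESAIM Control Optim. Calc. Var.}, 22:1264--1281, 2016.

\bibitem{RT} J.~Rauch and M.~Taylor. Exponential decay of solutions to hyperbolic equations in bounded domains. \emph{Indiana Univ. Math. J.}, 24:79--86, 1974.

\bibitem{RS} M.~Reed and B.~Simon. \emph{Methods of Modern Mathematical Physics I: Functional Analysis}. Academic Press, revised edition, 1980.

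\end{thebibliography}
\end{document}
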